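# The Weingarten expansion converges uniformly in the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that integrals $\int e^{N\operatorname{Tr}V}$ over any number of independent Haar unitary, orthogonal or symplectic matrices do not vanish when the noncommutative polynomial $V$ has small *complex* coefficients. The smallness condition is explicit and depends neither on $N$ nor on the number of matrices. In a region of the same kind we prove the full $1/N$ expansion, with a factorial remainder bound that gives the optimal accuracy $e^{-cN}$. This establishes the topological expansion conjecture, previously known for two particular unitary integrals, for all polynomial potentials and all classical groups. The main tool is a maximum principle on the complexified group, driven by Ricci curvature.

## 1. Introduction

### 1.1 The problem

Weingarten calculus [W, C, CS] computes Haar moments of each fixed degree. Matsumoto [M] showed that the orthogonal Weingarten function also computes the moments of inverse real Wishart matrices. The integrals that motivated the calculus, however, involve all degrees at once. For symmetric $A,B$, for example,

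$$\int_{O(N)}e^{zN\operatorname{Tr}(AUBU^{-1})}dU=\sum_{n\ge0}\frac{(zN)^n}{n!}\sum_{\mathfrak m,\mathfrak n\in\mathcal M(2n)}\mathrm{Wg}^O(\mathfrak m^{-1}\mathfrak n;N)\,p_{\mathfrak m}(A)\,p_{\mathfrak n}(B).\tag{1}$$

Here $\mathcal M(2n)$ is the set of perfect matchings, and $p_{\mathfrak m}$ is the power sum indexed by the coset type of $\mathfrak m$. This orthogonal Harish-Chandra–Itzykson–Zuber (HCIZ) integral is the non-elementary factor in the eigenvalue density of a real Wishart matrix [J]. Weingarten's own motivating example was lattice gauge theory.

Each Taylor coefficient of the logarithm of such an integral has an expansion in $1/N$. Two basic questions follow.

1. Does the Taylor series converge in a disc independent of $N$? Equivalently, do the complex zeros of the integral stay away from the origin?
2. Can the series and the $1/N$ expansion be interchanged?

Estimates on Weingarten functions do not answer these questions. The large-$N$ approximation of $\mathrm{Wg}$ is uniform only for $n=o(N^{2/3})$ [Ni], whereas terms with $n$ of order $N^2$ matter in (1).

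### 1.2 Previous results

**Real actions.** Guionnet and Zeitouni [GZ] found the leading asymptotics of real HCIZ integrals. For small polynomial potentials with $\operatorname{Tr}V$ real, Collins, Guionnet and Maurel-Segala [CGM] obtained the leading order on $U(N)$ and $O(N)$. Guionnet and Novak [GN] and Buc-d'Alché [B] obtained all orders on $U(N)$. These proofs use positivity of the measure. As noted in [B], the radius of convergence of the free energy may a priori depend on $N$. Formal expansions for smooth potentials are given in [CN].

**Complex actions.** Uniform non-vanishing of the unitary HCIZ integral was conjectured in [GGN]. Novak [No] calls the positive answer to both questions the *topological expansion conjecture*. He proves it for the unitary HCIZ and Brézin–Gross–Witten integrals, using their Schur function expansions. His radius is unspecified and his remainder is $o(N^{2-2k})$. I know of no such result for (1) at full rank, or for general potentials on any of the classical groups.

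**Lattice gauge theory.** The cluster expansion [OS] gives analyticity in a disc of 't Hooft couplings that shrinks as $N$ grows. For small real 't Hooft coupling, large-$N$ expansions [Ch, CJ], a mass gap [SZZ] and the area law [CNS] are known. See [L] for the heat-kernel action.

### 1.3 Results

Let $G$ be one of $U(N)$, $SU(N)$, $O(N)$, $SO(N)$ or, for even $N$, the compact symplectic group $USp(N)\subset U(N)$. Let $E$ be a finite set. With Haar probability measure on $G^E$, put

$$Z(S)=\int_{G^E}e^{S}\,dU,\qquad \langle f\rangle_S=Z(S)^{-1}\int_{G^E}fe^S\,dU .$$

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_1$ for the trace norm, and $\operatorname{tr}=N^{-1}\operatorname{Tr}$. "Holomorphic on a compact set" means holomorphic in a neighbourhood of it. Let

$$B_\rho=\{(X,Y)\in M_N(\mathbb C)^2:\ \|X\|,\|Y\|\le\rho\},$$

and embed $G$ in $B_1$ by $U\mapsto(U,U^{-1})$.

**Theorem A (no zeros).** *Let $S$ be holomorphic on $B_8^E$. Suppose that for each $e\in E$ the matrices of partial derivatives $\partial S/\partial X_e$ and $\partial S/\partial Y_e$ have operator norm at most $N/1000$ on $B_8^E$. Then $Z(S)\ne0$, and for every $f$ holomorphic on $B_8^E$,*

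$$\langle f\rangle_S\in\operatorname{conv}f(B_7^E).$$

Thus the oscillating measure obeys the same bounds as a probability measure on matrices of norm at most $7$.

A *word* of degree $\ell$ is an expression $w=A_0U_{e_1}^{\pm1}A_1\cdots U_{e_\ell}^{\pm1}A_\ell$, where the $A_i$ are complex matrices with $\|A_i\|\le1$. Let $\deg_ew$ be the number of letters $U_e^{\pm1}$ in $w$. A *string* is a list $s=(w_1,\dots,w_k)$ of words of positive degree. Its degree is the sum of their degrees, and $W_s=\prod_i\operatorname{tr}w_i$. Consider finite sums

$$S=N\sum_pt_p\operatorname{Tr}V_p,\qquad t_p\in\mathbb C,\qquad \|t\|:=\max_{e}\sum_p|t_p|\deg_eV_p ,\tag{2}$$

where the $V_p$ are words with $1\le\deg V_p\le D$. Replacing $U_e,U_e^{-1}$ by $X_e,Y_e$, we see that Theorem A applies whenever

$$8^{D-1}\|t\|\le10^{-3}.\tag{3}$$

In the orthogonal case put $X^\sharp=X^T$. In the symplectic case put $X^\sharp=JX^TJ^{-1}$, with $J$ the standard symplectic matrix. In both cases $U^\sharp=U^{-1}$ on $G$.

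**Theorem B (the $1/N$ expansion).** *Let $S$ be as in (2), with $\|t\|\le100^{-D-1}$. For all $N$, all $m\ge0$ and every string $s$ of degree $\ell\ge1$,*

$$\Big|\langle W_s\rangle_S-\sum_{j<m}\frac{\Phi_j(s)}{N^j}\Big|\le4\cdot300^{\ell}\;m!\Big(\frac{100D}{N}\Big)^m,\tag{4}$$

$$\Big|\frac{\log Z(S)}{N^2}-\sum_{j<m}\frac{F_j}{N^j}\Big|\le4\cdot300^{D}\Big(\sum_p|t_p|\Big)\,m!\Big(\frac{100D}{N}\Big)^m.\tag{5}$$

*The logarithm is continued from $t=0$. The quantities $\Phi_j(s)$ and $F_j$ are the power series in $t$ given by formal Weingarten calculus, and they converge absolutely. Their coefficients are polynomials, independent of $N$, in normalized traces of products of the matrices $A_i$ (and $A_i^\sharp$). For $U(N)$ and $SU(N)$ only even $j$ occur.*

Taking $m=\lfloor N/(100D)\rfloor$ makes the errors $O(2^{-N/(100D)})$. Exponential accuracy is best possible (§5.4). To my knowledge this remainder bound is new even for real potentials.

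Both theorems rest on a criterion with better constants. Let $K$ and $\kappa$ be as follows.

| $K$ | $SU(N)$, $N\ge2$ | $SO(N)$, $N\ge3$ | $USp(N)$ |
|---|---|---|---|
| $\kappa$ | $N/2$ | $(N-2)/4$ | $(N+2)/4$ |

The number $\kappa\ge N/12$ is the Ricci curvature of $K$ for the inner product $-\operatorname{Tr}XY$ on its Lie algebra $\mathfrak k$. In the complexified group $K_{\mathbb C}$ define the tube

$$T_r=\{ke^H:\ k\in K,\ H\in i\mathfrak k,\ \|H\|\le r\}=\{g\in K_{\mathbb C}:\ \|g\|,\|g^{-1}\|\le e^r\}.$$

For $W\in\mathfrak k_{\mathbb C}$, let $\partial_{e,W}$ be differentiation along $g_e\mapsto g_e\exp(\tau W)$. Fix an orthonormal basis $(\xi_a)$ of $\mathfrak k$, and put $\nabla_eS=\sum_a(\partial_{e,\xi_a}S)\,\xi_a$.

**Theorem C (curvature criterion).** *Let $r>0$ and let $S$ be holomorphic on $T_r^E$. Suppose that for all $e\in E$, $g\in T_r^E$ and unit vectors $v\in\mathbb C^N$,*

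$$g_e^*g_ev=e^{\pm2r}v\quad\Longrightarrow\quad\pm\operatorname{Re}\big(v^*\,\nabla_eS(g)\,v\big)<\kappa\tanh r.\tag{6}$$

*This holds in particular if $\|\nabla_eS\|<\kappa\tanh r$ on $T_r^E$ for all $e$. Then $Z(S)\neq0$ for the group $K$, and $\langle f\rangle_S\in\operatorname{conv}f(T_r^E)$ for every $f$ holomorphic on $T_r^E$.*

Section 5 gives applications to (1), to cumulants of all orders, and to lattice gauge theory.

**Sources of the method.** The operator in §2 is the generator of Parisi's complex Langevin equation [P], whose localization is studied in [CDK]. Condition (6) is a complex counterpart of the Bakry–Émery condition used for real actions in [SZZ]. Section 3 conditions on the determinant, as in [CNS], and combines a Dobrushin-type sweep with the Schwarz lemma. Section 4 treats loop equations as a contraction, following [Ch], with weights chosen to reach degrees proportional to $N$.

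## 2. Proof of Theorem C

### 2.1 The Laplacian at a maximum

We first take one copy of $K$. Write $\Delta=\sum_a\partial_{\xi_a}^2$.

**Lemma 1.** *Let $f$ be holomorphic on $T_r$, and suppose $\operatorname{Re}f$ attains its maximum over $T_r$ at $g=ke^H$. Then there are an orthonormal basis $(v_j)$ of $\mathbb C^N$ with $Hv_j=h_jv_j$, and real numbers $q_j$, such that:*

1. *if $q_j\ne0$, then $h_j=r\operatorname{sgn}q_j$;*
2. *$\operatorname{Re}\partial_Wf(g)=\sum_jq_j\operatorname{Re}(v_j^*Wv_j)$ for all $W\in\mathfrak k_{\mathbb C}$;*
3. *$\operatorname{Re}\Delta f(g)\le-\kappa\tanh r\,\sum_j|q_j|$.*

*Proof.* The tube is invariant under left and right multiplication by $K$, so we may assume $k=I$. Put

$$b=e^{H/2},\qquad F(W)=f(be^Wb)=f\big(g\,e^{b^{-1}Wb}\big),\qquad\lambda(W)=\operatorname{Re}dF_0(W).$$

Conjugation by $b$ preserves the complex bilinear form $-\operatorname{Tr}XY$ on $\mathfrak k_{\mathbb C}$. Hence

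$$\Delta f(g)=\sum_ad^2F_0(\xi_a,\xi_a)$$

for every orthonormal basis $(\xi_a)$ of $\mathfrak k$.

*First-order conditions.* For $X\in\mathfrak k$ put $X_\pm=e^{\pm\operatorname{ad}H/2}X$. The curves $e^{\tau X}g$ and $ge^{\tau X}$, $\tau\in\mathbb R$, stay in $T_r$. So $\lambda(X_\pm)=0$. Taking sums and differences, $\lambda$ vanishes on

$$\cosh(\tfrac12\operatorname{ad}H)\,\mathfrak k=\mathfrak k\qquad\text{and}\qquad\sinh(\tfrac12\operatorname{ad}H)\,\mathfrak k=[H,\mathfrak k].$$

The first fact gives $\lambda(W)=\operatorname{Re}\operatorname{Tr}(PW)$ for some $P\in i\mathfrak k$. The second gives $[P,H]=0$.

Choose a maximal abelian subalgebra $\mathfrak t\subset\mathfrak k$ containing $iH$ and $iP$. Maximality along the curves $e^{H+\tau(H'-H)}$, $0\le\tau\le1$, gives

$$\operatorname{Tr}P(H'-H)\le0\qquad\text{for all }H'\in i\mathfrak t\text{ with }\|H'\|\le r.\tag{7}$$

*Second-order conditions.* The orthogonal complement of $\mathfrak t$ is an orthogonal sum of planes, one for each pair of roots $\pm\alpha$. Each plane has an orthonormal basis $X,Y$ with

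$$[H',X]=i\alpha(H')Y,\qquad[H',Y]=-i\alpha(H')X\qquad(H'\in i\mathfrak t).$$

Put $c=\cosh(\alpha(H)/2)$ and $s=\sinh(\alpha(H)/2)$. Then $X_\pm=cX\pm isY$. The Baker–Campbell–Hausdorff formula gives

$$e^{\tau X}ge^{\tau X}=b\,e^{\tau X_-}e^{\tau X_+}\,b=b\exp\big(2c\tau X+cs\tau^2\,i[X,Y]+O(\tau^3)\big)\,b .$$

This curve stays in $T_r$, so the coefficient of $\tau^2$ in $\operatorname{Re}f$ along it is at most $0$:

$$2c^2\operatorname{Re}d^2F_0(X,X)+cs\,\lambda(i[X,Y])\le0 .$$

Also $\lambda(i[X,Y])=i\operatorname{Tr}([P,X]Y)=\alpha(P)$. Thus

$$\operatorname{Re}d^2F_0(X,X)\le-\tfrac12\alpha(P)\tanh(\alpha(H)/2).$$

The basis $(Y,-X)$ gives the same bound for $Y$. For $X\in\mathfrak t$, the curve $be^{\tau X}b$ stays in $T_r$, so $\operatorname{Re}d^2F_0(X,X)\le0$. Summing,

$$\operatorname{Re}\Delta f(g)\le-\Sigma,\qquad\Sigma:=\sum_{\alpha>0}\alpha(P)\tanh\frac{\alpha(H)}2 .$$

Let $(v_j)$ be an orthonormal basis diagonalizing $\mathfrak t$. It remains to define $q$ and bound $\Sigma$ from below.

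*The case $SU(N)$.* Here $i\mathfrak t$ consists of the real diagonal matrices of trace zero. By (7) and linear programming duality, $P=\operatorname{diag}(q)+\gamma I$ with $\gamma\in\mathbb R$ and $q$ satisfying assertion 1. The positive roots are $h_i-h_j$ with $i<j$, so

$$\Sigma=\sum_iq_i\sum_j\tanh\frac{h_i-h_j}2 .$$

Suppose $h_i=r$. Concavity of $\tanh$ on $[0,r]$ and $\sum_jh_j=0$ show that the inner sum is at least

$$\sum_j\frac{r-h_j}{2r}\tanh r=\frac N2\tanh r.$$

The case $h_i=-r$ is symmetric. This proves assertion 3.

*The cases $SO(2n)$, $SO(2n+1)$, $USp(2n)$.* Elements of $i\mathfrak t$ have eigenvalues $\pm h_1,\dots,\pm h_n$, with $h_1,\dots,h_n$ arbitrary real numbers, and an extra $0$ if $N$ is odd. Let the $q_j$ be the eigenvalues of $P$. Then (7) gives assertion 1.

The positive roots are $h_i\pm h_j$ for $i<j\le n$, together with $h_i$ for $SO(2n+1)$ and $2h_i$ for $USp(2n)$. Hence

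$$\Sigma=\sum_{i\le n}q_i\Big[\sum_{j\le n,\ j\ne i}\frac{2\sinh h_i}{\cosh h_i+\cosh h_j}+\theta(h_i)\Big],$$

where $\theta(h)$ is $0$, $\tanh(h/2)$ or $2\tanh h$, respectively. If $h_i=r$, each fraction is at least $\tanh r$. Also $\tanh(r/2)\ge\frac12\tanh r$. The bracket is therefore at least $\tanh r$ times $n-1$, $n-\frac12$ or $n+1$, respectively. In each case this is $2\kappa\tanh r$. The case $h_i=-r$ is symmetric. Since $\sum_{j\le N}|q_j|=2\sum_{i\le n}|q_i|$, assertion 3 follows.

Finally, assertion 2 holds in all cases because $\partial_Wf(g)=dF_0(bWb^{-1})$, the matrix $b$ commutes with $P$, and $\operatorname{Tr}W=0$. ∎

### 2.2 The maximum principle

Let $S$ and $f$ be as in Theorem C. Choose $R>r$ so that both are holomorphic on $T_R^E$. Let $\Omega$ be the interior of $T_R^E$, which is connected. Define

$$\mathcal Lu=\sum_{e,a}\big(\partial_{e,\xi_a}^2u+\partial_{e,\xi_a}S\cdot\partial_{e,\xi_a}u\big).$$

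**Lemma 2.** *Let $u$ be holomorphic on $\Omega$, and let $g$ maximize $\operatorname{Re}u$ over $T_r^E$. Then $\operatorname{Re}\mathcal Lu(g)\le0$, with equality only if $u$ is constant.*

*Proof.* Write $g_e=k_e\exp(H_e)$, so that $g_e^*g_e=\exp(2H_e)$. Applying Lemma 1 in each coordinate gives

$$\operatorname{Re}\mathcal Lu(g)\le\sum_{e,j}|q_{e,j}|\Big(\operatorname{sgn}(q_{e,j})\operatorname{Re}\big(v_{e,j}^*\nabla_eS(g)\,v_{e,j}\big)-\kappa\tanh r\Big).$$

By (6), this is negative unless all $q_{e,j}$ vanish.

Suppose they all vanish. Then $du(g)=0$. Put $\psi(\zeta)=u\big((k_e\exp(\zeta H_e))_{e}\big)$. For $|\zeta|\le1$ the argument lies in $T_r^E$. So $\operatorname{Re}\psi$ attains its maximum over the closed unit disc at $\zeta=1$, where $\psi'(1)=0$. By Hopf's boundary lemma, $\psi$ is constant. Therefore $\operatorname{Re}u$ also attains its maximum at $(k_e)_e$, an interior point of $T_r^E$. Hence $u$ is constant. ∎

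### 2.3 The Fredholm alternative

Let $\mathcal H$ be the Hilbert space of holomorphic functions on $\Omega$ that are square integrable for the Haar measure of the unimodular group $K_{\mathbb C}^E$. Convergence in $\mathcal H$ implies locally uniform convergence of all derivatives.

The group $K^E$ acts unitarily and strongly continuously on $\mathcal H$ by right translations. Restriction $\mathcal H\to L^2(K^E)$ is equivariant, and it is injective by the identity theorem. By the Peter–Weyl theorem, $\mathcal H$ is therefore an orthogonal sum of finite-dimensional isotypic components.

The operator $-\Delta_E=-\sum_{e,a}\partial_{e,\xi_a}^2$ acts on these components by Casimir eigenvalues, which are nonnegative and tend to infinity. It is thus self-adjoint with compact resolvent. Let $\mathcal D$ be its domain, with the graph norm. On finite sums of isotypic vectors, and hence on $\mathcal D$,

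$$\sum_{e,a}\|\partial_{e,\xi_a}u\|_{\mathcal H}^2=(-\Delta_Eu,u)_{\mathcal H}.$$

Since $\mathcal D$ embeds compactly in $\mathcal H$, this shows that each $\partial_{e,\xi_a}:\mathcal D\to\mathcal H$ is compact. Multiplication by $\partial_{e,\xi_a}S$ is bounded on $\mathcal H$. So $\mathcal L:\mathcal D\to\mathcal H$ is a compact perturbation of the isomorphism $\Delta_E-1$, and is Fredholm of index zero.

By Lemma 2, the kernel of $\mathcal L$ consists of the constants. Its range therefore has codimension one. The functional $\mu(h)=\int_{K^E}he^S\,dU$ vanishes on the range, by integration by parts. It is nonzero, since $\mu(e^{-S})=1$. Hence

$$\operatorname{ran}\mathcal L=\ker\mu .$$

If $Z(S)=\mu(1)$ were zero, we could solve $\mathcal Lu=1$. This contradicts Lemma 2, so $Z(S)\ne0$.

Now let $\gamma\in\mathbb C$ and solve $\mathcal Lu=\gamma(f-\langle f\rangle_S)$. Lemma 2 gives a point $g\in T_r^E$ with $\operatorname{Re}\gamma f(g)\le\operatorname{Re}\gamma\langle f\rangle_S$. So no line strictly separates $\langle f\rangle_S$ from the compact set $f(T_r^E)$. This proves Theorem C. ∎

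We will compute gradients as follows. Let $\pi$ be the orthogonal projection of $M_N(\mathbb C)$ onto $\mathfrak k_{\mathbb C}$. It is $M\mapsto M-(\operatorname{tr}M)I$ for $SU(N)$, and $M\mapsto(M-M^\sharp)/2$ otherwise. Then

$$\partial_WS=\operatorname{Tr}(MW)\ \text{ for all }W\in\mathfrak k_{\mathbb C}\quad\Longrightarrow\quad\nabla S=-\pi(M),\quad\|\nabla S\|\le2\|M\|.\tag{8}$$

## 3. Proof of Theorem A

Theorem C does not cover $U(N)$, which has a flat direction, or $O(N)$, which is disconnected. We first handle a single matrix, and then pass to products with no loss in $|E|$.

Let $K=SU(N)$ if $G=U(N)$, let $K=SO(N)$ if $G=O(N)$, and let $K=G$ otherwise.

**Lemma 3.** *A polynomial of degree less than $N$ in the entries of $U$ and $U^{-1}$ has the same average over every coset of $K$ in $G$.*

*Proof.* The average over $e^{i\vartheta}SU(N)$ is a trigonometric polynomial in $\vartheta$ of degree less than $N$. It has period $2\pi/N$, so it is constant.

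On $O(N)$, a monomial of degree less than $N$ involves no entry from some row of $U$. Changing the sign of that row preserves the monomial and exchanges the two cosets. ∎

**Lemma 4.** *Theorem A holds when $|E|=1$.*

*Proof.* Put $c=10^{-3}$ and normalize $S(0)=0$. The hypothesis says that the derivative of $S$ in a direction $(\dot X,\dot Y)$ has modulus at most $cN(\|\dot X\|_1+\|\dot Y\|_1)$. We first show that

$$Z(S)\ne0\qquad\text{and}\qquad|\langle f\rangle_S|\le\tfrac54\sup_{B_2}|f|.\tag{9}$$

If $N\le2$, then $|S|\le2cN^2\le0.008$ on $G$, and (9) is immediate.

Let $N\ge3$ and $r=\log2$. For $v\in G$ and $|\zeta|\le2$, define

$$S_{v,\zeta}(g)=S(\zeta vg,\ \zeta g^{-1}v^{-1}),\qquad g\in T_r .$$

The argument lies in $B_4$, and $|\partial_WS_{v,\zeta}|\le8cN\|W\|_1$ for every matrix $W$. By (8),

$$\|\nabla S_{v,\zeta}\|\le16cN<\frac N{12}\cdot\frac35\le\kappa\tanh r .$$

By Theorem C, $Z_v(\zeta)=\int_Ke^{S_{v,\zeta}}dg$ has no zeros in $|\zeta|\le2$. Moreover $|\partial_\zeta S_{v,\zeta}|\le4cN^2$ on $T_r$. Theorem C therefore gives $|Z_v'/Z_v|\le4cN^2$, and so $|\log Z_v|\le8cN^2$.

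By Lemma 3, the Taylor coefficients of $Z_v$ of order less than $N$ do not depend on $v$. Thus $\log Z_v-\log Z_I$ vanishes to order $N$ at $0$. By the Schwarz lemma, its value $\eta_v$ at $\zeta=1$ satisfies

$$|\eta_v|\le16cN^22^{-N}\le0.018 .$$

In particular $|e^{\eta_v}-1|\le0.02$. Hence $Z(S)=Z_I(1)\int_Ge^{\eta_v}dv\ne0$, and

$$\langle f\rangle_S=\frac{\int_Ge^{\eta_v}\,\langle f(v\,\cdot)\rangle_{S_{v,1}}\,dv}{\int_Ge^{\eta_v}dv}.$$

By Theorem C, each inner average has modulus at most $\sup_{B_2}|f|$. This proves (9).

Now suppose $\operatorname{Re}f\ge0$ on $B_7$. Carathéodory's inequality states that

$$|h(\zeta)-h(0)|\le\frac{2|\zeta|}{1-|\zeta|}\operatorname{Re}h(0)$$

when $h$ is holomorphic with $\operatorname{Re}h\ge0$ on the unit disc. Apply it on complex lines through $0$, with $|\zeta|=2/7$. It gives $\sup_{B_2}|f-f(0)|\le\frac45\operatorname{Re}f(0)$. Applying (9) to $f-f(0)$, we get $\operatorname{Re}\langle f\rangle_S\ge0$.

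For general $f$, apply this to affine functions of $f$. It shows that every closed half-plane containing $f(B_7)$ contains $\langle f\rangle_S$. ∎

*Proof of Theorem A.* For $x\in B_8^E$ define

$$(P_ef)(x)=\frac{\int_Gfe^S\,dU_e}{\int_Ge^S\,dU_e},$$

with the coordinates other than $e$ frozen at their values in $x$. By Lemma 4 the denominator does not vanish, so $P_ef$ is holomorphic on $B_8^E$. By the same lemma, $(P_ef)(x)$ lies in the convex hull of the values of $f$ obtained by letting $x_e$ range over $B_7$.

Let $P$ be the product of all the $P_e$, in some order. Then

$$(Pf)(B_8^E)\subset\operatorname{conv}f(B_7^E),\qquad\int_{G^E}(Pf)\,e^S=\int_{G^E}fe^S .$$

The second identity follows from Fubini's theorem.

For $x,y\in B_7^E$, the function $\zeta\mapsto Pf(\zeta x)-Pf(\zeta y)$ vanishes at $0$. On $|\zeta|\le8/7$ it is bounded by $\operatorname{diam}f(B_7^E)$. By the Schwarz lemma,

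$$\operatorname{diam}\,(Pf)(B_7^E)\le\tfrac78\operatorname{diam}f(B_7^E).$$

The nested compact sets $\operatorname{conv}\,(P^nf)(B_7^E)$ therefore shrink to a single point $a(f)\in\operatorname{conv}f(B_7^E)$. It follows that $\int fe^S=a(f)Z(S)$.

Taking $f=e^{-S}$ shows that $Z(S)\ne0$. Then $\langle f\rangle_S=a(f)$ for every $f$. ∎

## 4. Proof of Theorem B

For $|z|\le4$, the action $zS$ satisfies (3). Write $\langle W_s\rangle_{zS}=\sum_n\varphi_n(s)z^n$. Theorem A and Cauchy's inequality give

$$|\varphi_n(s)|\le7^{\deg s}\,4^{-n}\qquad\text{for all }n\text{ and }N.\tag{10}$$

This controls the high orders. We control the orders up to a small multiple of $N$ by loop equations.

### 4.1 Loop equations

First let $G=U(N)$, $O(N)$ or $USp(N)$, and put $\sigma=0$, $1$ or $-1$, respectively. Take an orthonormal basis $(\xi_a)$ of the Lie algebra, and multiply it by $\sqrt2$ if $\sigma\ne0$. The standard Casimir identities are

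$$-\sum_a\xi_aX\xi_a=(\operatorname{Tr}X)I-\sigma X^\sharp,\qquad-\sum_a\operatorname{Tr}(\xi_aX)\operatorname{Tr}(\xi_aY)=\operatorname{Tr}(\widetilde XY),$$

where $\widetilde X=X-\sigma^2X^\sharp$. Terms containing $\sharp$ are absent when $\sigma=0$. The operation $\sharp$ takes a word to a word of the same degree.

Let $s=(w_1,\dots,w_k)$ and $s'=(w_2,\dots,w_k)$. Mark the first random letter of $w_1$, say $U_e^{\pm1}$. The derivative $\partial_{e,\xi}$ inserts $\xi$ just after a letter $U_e$, or $-\xi$ just before a letter $U_e^{-1}$. Call this position the *gap* of the letter. Let $w$ be the cyclic rotation of $w_1$ that starts at the gap of the marked letter.

Below, $b$ ranges over unmarked occurrences of $U_e^{\pm1}$.

- Put $\epsilon_b=1$ if $b$ has the same exponent as the marked letter, and $\epsilon_b=-1$ otherwise.
- If $b$ lies in $w$, cut $w=u_bv_b$ at the gap of $b$.
- If $b$ lies in another word, let $y_b$ be the rotation of that word starting at the gap of $b$.

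Expand the identity $\sum_a\int\partial_{e,\xi_a}\big[\operatorname{tr}(\xi_aw)\,W_{s'}\,e^{zS}\big]dU=0$. The marked letter contributes $\mp(N-\sigma)W_s$. Dividing by $\mp NZ(zS)$ and putting $x=1/N$, we obtain

$$\begin{aligned}\langle W_s\rangle={}&-\sum_{b\in w}\epsilon_b\langle\operatorname{tr}u_b\,\operatorname{tr}v_b\;W_{s'}\rangle\\&+\sigma x\Big(\langle W_s\rangle+\sum_{b\in w}\epsilon_b\langle\operatorname{tr}(u_b^\sharp v_b)\,W_{s'}\rangle\Big)\\&-x^2\sum_{i\ge2}\sum_{b\in w_i}\epsilon_b\langle\operatorname{tr}(\widetilde w\,y_b)\,W_{s'\setminus w_i}\rangle\\&-z\sum_pt_p\sum_{b\in V_p}\epsilon_b\langle\operatorname{tr}(\widetilde w\,y_b)\,W_{s'}\rangle .\end{aligned}\tag{11}$$

We simplify the first line as follows. Let $d=\deg w$, and suppose $b$ is the $j$-th random letter after the marked one in cyclic order, so that $1\le j<d$.

- If $\epsilon_b=1$, the two words have degrees $j$ and $d-j$.
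- If $\epsilon_b=-1$, one of them has the form $U_e^{-1}(\cdots)U_e$. We cancel this pair under the trace, leaving degrees $j-1$ and $d-j-1$.

The normalized trace of a word of degree zero is treated as a scalar coefficient. It has modulus at most $1$. We make no other cancellations.

### 4.2 Solving the equations for complex $x$

Fix an integer $L\ge1$. Let $I_L$ be the set of pairs $(s,n)$ with $n\ge0$ and $\deg s+nD\le L$, where $s$ may be empty. Taking the coefficient of $z^n$ in (11) gives a closed linear system on $I_L$:

$$\varphi=\delta+\mathcal R_x\varphi .\tag{12}$$

Here $\delta$ is the indicator of $(\varnothing,0)$, and $\mathcal R_x\varphi$ is zero on the empty string. The last line of (11) involves $\varphi_{n-1}$, and the other lines involve $\varphi_n$. We now regard $x$ as a free complex parameter.

Define

$$q(j)=j^{-2}+L^{-1},\qquad\omega(0)=1,\qquad\omega(j)=100^{j-1}q(j)\quad(1\le j\le L).$$

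The function $q$ is decreasing and $\sum_{j\le L}q(j)\le3$. Also $q(i)\le4q(j)$ whenever $i\ge j/2$. Consequently $\omega$ is nondecreasing and $1\le\omega(j)\le100^j$. For arguments between $1$ and $L$, we also have

$$\sum_{j=1}^{d-1}\omega(j)\omega(d-j)\le0.24\,\omega(d),\qquad\omega(i+j)\le100L\,\omega(i)\omega(j),\qquad\omega(i+j)\le100^j\omega(i).\tag{13}$$

For the first inequality, one of $j$ and $d-j$ is at least $d/2$, so $\sum_jq(j)q(d-j)\le2\cdot3\cdot4\,q(d)$. The second uses $q\ge1/L$.

Give functions on $I_L$ the norm

$$\|\psi\|_L=\sup_{(s,n)\in I_L}\frac{4^n|\psi_n(s)|}{\prod_{w\in s}\omega(\deg w)}.$$

By (13) and the monotonicity of $\omega$, the four lines of (11) define operators of norm at most

$$0.24,\qquad L|x|,\qquad200L^2|x|^2,\qquad8\cdot100^D\|t\|.$$

For $|x|\le1/(50L)$, these sum to at most $0.24+0.02+0.08+0.08<\frac12$.

So (12) has a unique solution of finite norm, namely $\sum_i\mathcal R_x^i\delta$. Denote it by $\Psi_n(s;x)$. It is holomorphic in $x$, and $\|\Psi-\delta\|_L\le1$. Hence for nonempty $s$,

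$$\Psi_n(s;x)=\sum_j\Phi_{n,j}(s)\,x^j,\qquad|\Psi_n(s;x)|\le100^{\deg s}\,4^{-n}\quad\text{for }|x|\le\frac1{50L}.\tag{14}$$

Each use of the first line of (11) strictly decreases the nonnegative integer $2\deg s-\#\{\text{words of }s\}$. Each use of another line contributes a power of $x$ or lowers $n$. Thus $\Phi_{n,j}(s)$ is a finite sum. It is a polynomial in $t$ and in normalized traces of the deterministic matrices. It is homogeneous of degree $n$ in $t$, and as a polynomial it does not depend on $L$ or $N$. If $\sigma=0$, it vanishes for odd $j$.

The true coefficients have finite norm by (10), and they solve (12) with $x=1/N$. By uniqueness,

$$\varphi_n(s)=\Psi_n(s;1/N)\qquad\text{whenever }N\ge50(\deg s+nD).\tag{15}$$

The coefficient $\varphi_n(s)$ is a polynomial in Haar moments of degree at most $\deg s+nD$. By Lemma 3, (15) therefore also holds for $SU(N)$ with $\sigma=0$, and for $SO(N)$ with $\sigma=1$.

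Replacing each $A_i$ by $A_i\otimes I_k$ preserves normalized traces and replaces $N$ by $kN$. So (15) shows that $\Psi_n(s;x)$ agrees with the rational function given by Weingarten's formula at $x=1/(kN)$, for all large $k$. The $\Phi_{n,j}(s)$ are therefore the coefficients of the formal Weingarten expansion.

### 4.3 Summation

Let $\ell=\deg s$. For each $n$, put

$$L=\ell+nD,\qquad M=100^\ell4^{-n},\qquad y=50L/N.$$

By (14), $|\Phi_{n,j}(s)|\le M(50L)^j$. We claim that for all $N$,

$$\Big|\varphi_n(s)-\sum_{j<m}\Phi_{n,j}(s)N^{-j}\Big|\le(m+1)\,M\,y^m.\tag{16}$$

Suppose $y\le1$. The Taylor remainder of $\Psi_n$ is bounded by $(m+1)M$ on the disc in (14), and it vanishes to order $m$ at $0$. The Schwarz lemma and (15) give (16).

Suppose $y>1$. By (10), the left side is at most $M+M\sum_{j<m}y^j$, which again gives (16).

Since $(\ell+nD)^m\le D^m\,m!\,e^{\ell+n}$ and $\sum_n(e/4)^n<4$, we have

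$$\sum_n100^\ell4^{-n}\big(50(\ell+nD)\big)^m\le4\cdot300^\ell\,m!\,(50D)^m .$$

Thus each series $\Phi_j(s):=\sum_n\Phi_{n,j}(s)$ converges absolutely. Summing (16) over $n$ and using $m+1\le2^m$ proves (4).

Finally,

$$\frac{\log Z(S)}{N^2}=\sum_pt_p\int_0^1\langle\operatorname{tr}V_p\rangle_{zS}\,dz=\sum_pt_p\sum_n\frac{\varphi_n(V_p)}{n+1}.$$

The same summation proves (5), with $F_j=\sum_pt_p\sum_n\Phi_{n,j}(V_p)/(n+1)$. ∎

## 5. Applications and sharpness

### 5.1 HCIZ integrals

**Corollary 5.** *Let $\|A\|,\|B\|\le1$ and $I_N(z)=\int_Ge^{zN\operatorname{Tr}(AUBU^{-1})}dU$. Then $I_N(z)\ne0$ and $|\log I_N(z)|\le3|z|N^2$ in each of the following cases:*

- *$G=U(N)$ and $|z|<1/16$;*
- *$G=O(N)$ with $N\ge3$, the matrices $A,B$ are complex symmetric, and $|z|<(N-2)/(32N)$.*

*For every classical group, the expansion (5) holds when $2|z|\le10^{-6}$.*

*Proof.* The case $U(1)$ is trivial. Otherwise we may integrate over $SU(N)$ or $SO(N)$ instead. For $U(N)$ this is because scalars cancel. For $O(N)$, a real symmetric $B$ commutes with a reflection, and the resulting identity extends to complex symmetric $B$ by analyticity.

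Take $e^{2r}=3$, so that $\tanh r=\frac12$. The commutator $[B,g^{-1}Ag]$ lies in $\mathfrak k_{\mathbb C}$. By (8), $\nabla S=-zN[B,g^{-1}Ag]$.

If $v$ is a unit vector with $g^*gv=e^{\pm2r}v$, then $\|gv\|=e^{\pm r}$ and $\|v^*g^{-1}\|=e^{\mp r}$. Hence

$$|v^*[B,g^{-1}Ag]v|\le e^r(e^r+e^{-r})=4 .$$

So (6) holds when $|z|<\kappa/(8N)$. The bound on the logarithm follows from $|\operatorname{tr}(AgBg^{-1})|\le3$ on $T_r$. The last assertion is Theorem B with $D=2$. ∎

### 5.2 Cumulants of all orders

**Corollary 6.** *Let $w$ be a word of degree $D\ge1$ in independent Haar matrices from $G$. For all $n\ge1$ and all $N$, the $n$-th cumulant of $\operatorname{Tr}w$ satisfies*

$$|c_n(\operatorname{Tr}w)|\le(n-1)!\;C^n\,N^{2-n},\qquad C=1000\,D\,8^D .$$

*For the groups of Theorem C one can take $C=100D^2$.*

*Proof.* For $S=zN\operatorname{Tr}w$ we have

$$\langle\operatorname{tr}w\rangle_S=\sum_{n\ge1}N^{n-2}c_n(\operatorname{Tr}w)\frac{z^{n-1}}{(n-1)!}.$$

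By Theorem A, this function is holomorphic and bounded by $7^D\le C$ on $|z|\le1/C$. Cauchy's inequality gives the first claim.

For the second, take $r=1/D$ and $|z|\le1/(100D^2)$. On $T_r^E$ we have $|\operatorname{tr}w|\le3$. By (8), each gradient has norm at most $6D|z|N\le0.06N/D$. This is less than $\kappa\tanh r$, because $\kappa\ge N/12$ and $\tanh(1/D)\ge0.76/D$. Apply Theorem C and Cauchy's inequality. ∎

### 5.3 Lattice gauge theory

Let $\Lambda$ be a finite set of plaquettes of $\mathbb Z^d$, $d\ge2$. Place a matrix from $G$ on each edge, and let $U_p$ be the product around the plaquette $p$. The Wilson action with complex 't Hooft coupling $\beta$ is

$$S=\frac{\beta N}2\sum_{p\in\Lambda}\operatorname{Tr}(U_p+U_p^{-1}).$$

Put $\beta_0=1/(96(d-1))$ for $SU(N)$, and $\beta_0=10^{-7}/(d-1)$ for the other groups.

**Corollary 7.** *For all $N$ and $\Lambda$, the partition function has no zeros in $|\beta|<\beta_0$.*

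*As $\Lambda$ increases to $\mathbb Z^d$ through cubes, the free energy $N^{-2}|\Lambda|^{-1}\log Z$ and all expectations of products of Wilson loops converge locally uniformly on this disc. The limits in turn converge locally uniformly as $N\to\infty$. All these limits are holomorphic.*

*If $2(d-1)|\beta|\le10^{-10}$, then (4) and (5) hold with $D=4$ in every volume. They also hold in infinite volume, with (5) taken per plaquette.*

*Proof.* Here $\|t\|\le2(d-1)|\beta|$, so (3) gives the smaller radius.

For $SU(N)$, take $e^{2r}=5/3$, so that $\tanh r=\frac14$. Each edge lies in at most $2(d-1)$ plaquettes. By (8),

$$\|\nabla_eS\|\le4e^{4r}(d-1)|\beta|N\le12(d-1)|\beta|N<N/8=\kappa\tanh r.$$

In both cases we get $Z\ne0$ and $|\langle W_s\rangle|\le7^{\deg s}$ throughout the disc.

The coefficient of $\beta^n$ in $\langle W_s\rangle$ is a sum of joint Haar cumulants of $W_s$ and $n$ plaquette terms. By independence, such a cumulant vanishes unless these objects are connected through shared edges. The coefficient is therefore independent of $\Lambda$ once $\Lambda$ contains a neighbourhood of $s$ whose size depends only on $n$. By (15), it converges as $N\to\infty$.

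Uniformly bounded holomorphic functions with convergent Taylor coefficients converge locally uniformly. This proves the convergence statements for Wilson loops. The derivative of the free energy is an average of plaquette expectations. The proportion of plaquettes near the boundary of a cube tends to zero, so the same argument applies to it.

The last assertion in finite volume is Theorem B. By (15), the coefficients $\Phi_{n,j}$ also stabilize as $\Lambda$ grows. The summable bounds of §4.3 then allow passage to the limit. ∎

### 5.4 Sharpness

**The gradient bound in Theorem A has the right order.** On $O(N)$, the action $S=i\tau U_{11}$ has gradient of norm $\tau$. Its partition function is

$$\Gamma(N/2)\,(2/\tau)^{N/2-1}J_{N/2-1}(\tau),$$

whose first positive zero is at $\tau\sim N/2$. So the constant $1/1000$ cannot be replaced by any constant greater than $1/2$.

**The accuracy in Theorem B is optimal.** On $U(N)$, take $S=tN\operatorname{Tr}(U+U^{-1})$ with small $t>0$. By [R], $\int|\operatorname{Tr}U|^{2n}dU$ counts the permutations of $n$ letters with no increasing subsequence longer than $N$. This equals $n!$ for $n\le N$. Hence $F_0=t^2$ and $F_j=0$ for $j\ge1$.

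The same formula gives $Z=e^{t^2N^2}(1-p_N)$. Here $p_N$ is the probability that a Poisson process of intensity $t^2N^2$ in the unit square contains an increasing chain of $N+1$ points. Requiring a point in each of $N+1$ equal diagonal squares gives

$$|\log Z-t^2N^2|\ge p_N\ge\big(1-e^{-t^2/4}\big)^{N+1}.$$

So no truncation of the $1/N$ expansion has an error smaller than exponential in $N$. In particular, $m!$ in (5) cannot be replaced by $(m!)^\theta$ with $\theta<1$, whatever the other constants.

## References

- [B] T. Buc-d'Alché, *Topological expansion of unitary integrals and maps*, arXiv:2304.12785.
- [C] B. Collins, *Moments and cumulants of polynomial random variables on unitary groups, the Itzykson–Zuber integral, and free probability*, Int. Math. Res. Not. (2003).
- [CDK] Z. Cai, X. Dong, Y. Kuang, *On the validity of complex Langevin method for path integral computations*, arXiv:2007.10198.
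- [CGM] B. Collins, A. Guionnet, E. Maurel-Segala, *Asymptotics of unitary and orthogonal matrix integrals*, arXiv:math/0608193.
- [Ch] S. Chatterjee, *Rigorous solution of strongly coupled SO(N) lattice gauge theory in the large N limit*, Comm. Math. Phys. 366 (2019).
- [CJ] S. Chatterjee, J. Jafarov, *The 1/N expansion for SO(N) lattice gauge theory at strong coupling*, arXiv:1604.04777.
- [CN] B. Collins, M. Nagatsu, *Smooth multi-trace statistics of classical ensembles*, arXiv:2602.04614.
- [CNS] S. Cao, R. Nissim, S. Sheffield, *Dynamical approach to area law for lattice Yang–Mills*, arXiv:2509.04688.
- [CS] B. Collins, P. Śniady, *Integration with respect to the Haar measure on unitary, orthogonal and symplectic group*, Comm. Math. Phys. 264 (2006).
- [GGN] I. Goulden, M. Guay-Paquet, J. Novak, *Monotone Hurwitz numbers and the HCIZ integral*, Ann. Math. Blaise Pascal 21 (2014).
- [GN] A. Guionnet, J. Novak, *Asymptotics of unitary multimatrix models: the Schwinger–Dyson lattice and topological recursion*, arXiv:1401.2703.
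- [GZ] A. Guionnet, O. Zeitouni, *Large deviations asymptotics for spherical integrals*, J. Funct. Anal. 188 (2002).
- [J] A. T. James, *Distributions of matrix variates and latent roots derived from normal samples*, Ann. Math. Statist. 35 (1964).
- [L] T. Lemoine, *The heat-kernel master field on $\mathbb Z^d$ at strong coupling*, arXiv:2606.28945.
- [M] S. Matsumoto, *General moments of the inverse real Wishart distribution and orthogonal Weingarten functions*, arXiv:1004.4717.
- [Ni] R. Nissim, *Sharp estimates for large N Weingarten functions*, arXiv:2502.15892.
- [No] J. Novak, *Topological expansion of oscillatory BGW and HCIZ integrals at strong coupling*, arXiv:2203.10746.
- [OS] K. Osterwalder, E. Seiler, *Gauge field theories on a lattice*, Ann. Physics 110 (1978).
- [P] G. Parisi, *On complex probabilities*, Phys. Lett. B 131 (1983).
- [R] E. Rains, *Increasing subsequences and the classical groups*, Electron. J. Combin. 5 (1998).
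- [SZZ] H. Shen, R. Zhu, X. Zhu, *A stochastic analysis approach to lattice Yang–Mills at strong coupling*, Comm. Math. Phys. 400 (2023).
- [W] D. Weingarten, *Asymptotic behavior of group integrals in the limit of infinite rank*, J. Math. Phys. 19 (1978).
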